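\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,textwidth=425pt,textheight=650pt]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\uG}{\underline{G}}
\newcommand{\uH}{\underline{H}}
\newcommand{\uZ}{\underline{Z}}
\newcommand{\uP}{\underline{P}}
\newcommand{\uQ}{\underline{Q}}
\newcommand{\uL}{\underline{L}}
\newcommand{\uU}{\underline{U}}
\newcommand{\uA}{\underline{A}}
\newcommand{\uB}{\underline{B}}
\newcommand{\uW}{\underline{W}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\jf}{\mathfrak{j}}
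\newcommand{\lf}{\mathfrak{l}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\e}{\epsilon}

\title[Scattering on real spherical spaces]{Scattering theory for real spherical spaces: The kernel of the Bernstein morphism}
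\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the set of real points of a unimodular real spherical homogeneous variety. By a theorem of Delorme, Knop, Kr\"otz and Schlichtkrull, the Bernstein morphism maps the twisted discrete spectra of the boundary degenerations of $X$ onto $L^2(X)$. We determine its kernel. The kernel is described by unitary scattering operators attached to the little Weyl group, and the Bernstein morphism becomes unitary when the spectral parameters are confined to the compression cone. No further hypothesis on $X$ or on its discrete series is needed. The main tool is a non-vanishing theorem for the constant terms of tempered functionals.
\end{abstract}

\maketitle

\section{Introduction}

Let $\uG$ be a connected reductive group and $\uH\subset\uG$ an algebraic subgroup, both defined over $\R$. We put $G=\uG(\R)$ and $\uZ=\uG/\uH$, and we study harmonic analysis on $X=\uZ(\R)$, which is a finite union of $G$-orbits. Two assumptions are in force throughout. The space $X$ is \emph{real spherical}: a minimal parabolic subgroup of $G$ has an open orbit on it. It is also \emph{unimodular}: it has a $G$-invariant smooth positive measure.

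The geometry of $X$ at infinity is encoded in a Euclidean space $\af_Z$ with a finite reflection group $W_Z$, the little Weyl group. The set $S$ of spherical roots cuts out a closed chamber $\af_Z^-$, the compression cone. For $I\subset S$ let $\af_I$ be the common kernel of the roots in $I$, and let $\af_I^{--}$ be the relatively open face of $\af_Z^-$ which spans $\af_I$. To $I$ belongs a boundary degeneration $X_I$ of $X$, with a right action of $A_I=\exp\af_I$. This action gives a unitary representation $\Rc$ of $A_I$ on $L^2(X_I)$. Hence $L^2(X_I)$ disintegrates into $G$-modules $L^2(X_I,\lambda)$, $\lambda\in\af_I$, on which $\Rc(\exp Y)=e^{i\la\lambda,Y\ra}$. Their discrete parts form the twisted discrete spectrum
$$\Lc_I:=L^2(X_I)_{\rm td}=\int^\oplus_{\af_I}L^2(X_I,\lambda)_{\rm d}\,d\lambda\,.$$

The main theorem of Delorme, Knop, Kr\"otz and Schlichtkrull \cite[Th.~11.11]{DKKS} states that a canonical continuous $G$-map, the Bernstein morphism
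$$B=\sum_{I\subset S}B_I:\ \bigoplus_{I\subset S}\Lc_I\to L^2(X)\,,$$
is surjective and isospectral. This gives the measure class of the Plancherel measure. It does not give the multiplicities or a Parseval identity, since $B$ has in general a large kernel. We determine this kernel and obtain the following.

\begin{theorem}\label{thm planch}{\rm (Plancherel formula)}
The Bernstein morphism restricts to a unitary isomorphism of $G$-modules
$$\bigoplus_{I\subset S}\ \int^\oplus_{\af_I^{--}}L^2(X_I,\lambda)_{\rm d}\,d\lambda\ \xrightarrow{\ \sim\ }\ L^2(X)\,.$$
\end{theorem}

The remaining parameters $\lambda\in\af_I$ are related to those in the compression cone by scattering operators. For $I,J\subset S$ put
$$W(J,I):=\{w|_{\af_I}\mid w\in W_Z,\ w\af_I=\af_J\},\qquad c(I):=\sum_{J\subset S}|W(J,I)|\,.$$

\begin{theorem}\label{thm scatter}{\rm (Scattering theorem)}
For every $w\in W(J,I)$ there is a unique unitary $G$-isomorphism $\sS_w:\Lc_I\to\Lc_J$ with
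$$B_J\sS_w=B_I\qquad\text{and}\qquad \sS_w\Rc(\exp Y)=\Rc(\exp wY)\sS_w\quad(Y\in\af_I)\,.$$
Moreover:
\begin{enumerate}
\item $\sS_{w'}\sS_w=\sS_{w'w}$ whenever $w'w$ is defined.
\item $B_J^*B_I=\sum_{w\in W(J,I)}\sS_w$. In particular, $B_I$ and $B_J$ have orthogonal images if $W(J,I)=\emptyset$.
\item $\ker B$ is the linear span of the vectors $f-\sS_wf$, where $I,J\subset S$, $f\in\Lc_I$ and $w\in W(J,I)$.
\item The map $f\mapsto\big(c(I)^{-1/2}B_I^*f\big)_{I\subset S}$ is an isometry of $L^2(X)$ onto
$$\Big\{(f_I)\in\bigoplus_{I\subset S}\Lc_I\ \Big|\ \sS_wf_I=f_J\text{ for all $I,J$ and }w\in W(J,I)\Big\}\,.$$
\end{enumerate}
\end{theorem}

Both theorems also hold for each $G$-orbit in $X$, see Remark \ref{rmk orbit}.

For reductive groups and symmetric spaces these statements belong to the Plancherel theorems of Harish-Chandra \cite{HC}, Delorme \cite{D1} and van den Ban--Schlichtkrull \cite{vdBS}; see also \cite[Sect.~14--15]{DKKS}. The form of Theorem \ref{thm scatter} is due to Sakellaridis and Venkatesh \cite[Th.~7.3.1]{SV}. They proved it for $p$-adic spherical varieties of wavefront type, assuming a generic injectivity condition and their Discrete Series Conjecture. The closest earlier results over $\R$ are those of Delorme \cite{D2,D3}, who proved a scattering theorem for real points of spherical varieties, conditional on an analogue of that conjecture. Kuit and Sayag \cite{KuS} settled the most continuous part, $I=\emptyset$, for all unimodular real spherical spaces. Our theorems cover all $I$ unconditionally. We do not assume that $G$ is split, that $X$ is of wavefront type, or that $\uZ$ is spherical over $\C$.

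Let us describe the proof. A tempered functional $\eta$ on an irreducible unitary representation $V$ has constant terms $\eta^{I,\lambda}$ with exponents $\lambda\in\af_I$. The length $|\lambda|$ is at most the length of the imaginary part of the infinitesimal character of $V$, and we call $\lambda$ \emph{full} if equality holds. The Maass--Selberg relations of \cite{DKKS} say that $\eta\mapsto\eta^{I,\lambda}$ is a surjective partial isometry between multiplicity spaces. What has to be found is its kernel. Our key result, Theorem \ref{thm nonvanishing}, asserts that every $\eta\ne0$ has a non-zero constant term with a full exponent in $\af_Z^-$, and another one with a full exponent in $-\af_Z^-$. It holds for each individual representation, so we never need to place a twisted discrete series in a family. This is why no Discrete Series Conjecture is required.

To prove Theorem \ref{thm nonvanishing} we write $V$ as a quotient of a principal series and test $\eta$ on vectors which concentrate at a point of its support. This method is taken from Kr\"otz, Kuit, Opdam and Schlichtkrull \cite{KKOS}, and it is also used in \cite{KuS}. We apply it in the possibly singular direction of the imaginary part of the parameter. The growth rate which results is a weighted sum of the amounts by which certain isotropic subspaces fail to be Lagrangian. Temperedness forces it to vanish, and the vanishing identifies the direction in which one leaves $X$ (Proposition \ref{prop defect}). This step is inspired by Knop's invariant collective motion \cite{Kn1}. We then separate the $W_Z$-orbits of exponents with Knop's invariant differential operators \cite{Kn2}, whose use in scattering theory is due to Delorme \cite{D2,D3}. Finally we pass from chamber to chamber by the classical reduction to corank one.

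As in \cite{DKKS} and \cite{SV}, the twisted discrete spectrum is the input of the Plancherel formula. We determine the imaginary parts of its infinitesimal characters (Corollary \ref{cor td}), but we do not classify it, and we do not settle the criterion for its existence conjectured in \cite{KKOS}. Nor do we prove that the scattering operators depend meromorphically on $\lambda$.

\section{Notions and Generalities}

This section fixes notation and states the results which we take from \cite{DKKS}, \cite{DKS} and \cite{KK}. Algebraic groups and varieties are underlined, their real points are not, and Lie algebras are denoted by the corresponding Fraktur letters.

Let $P=MAN$ be a minimal parabolic subgroup whose orbit through $z_0=\uH$ is open, with $M$ compact and $A=\exp\af$. Let $\bar N$ be opposite to $N$, and let $\rho_P$ be the half sum of the roots of $\nf$. Choose a maximal torus $\tf\subset\mf$, put $\jf=\af+i\tf$, and let $W_\jf$ be the Weyl group of $(\gf_\C,\jf_\C)$. We fix a non-degenerate invariant symmetric form $\kappa$ on $\gf$ which is positive definite on $\jf$. Its restriction to $\jf$ is written $\la\cdot,\cdot\ra$ and identifies $\jf^*$ with $\jf$. The symbol $\perp$ refers to $\kappa$. Real and imaginary parts in $\jf_\C$ are taken with respect to $\jf$.

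\subsection{Boundary degenerations}\label{subs degen}
For the following see \cite[Sect.~2, 4, 5]{DKKS}. The local structure theorem provides a parabolic subgroup $\uQ=\uL\,\uU\supset\uP$ such that
$$\uZ^\circ:=\uP\cdot z_0\simeq\uQ/(\uL\cap\uH)\,.$$
This is an affine variety. The orthogonal complement $\af_Z$ of $\af\cap\hf$ in $\af$ is central in $\lf$ and orthogonal to $\lf\cap\hf$. For $Y\in\af_Z$ put $\rho(Y)=\frac12\operatorname{tr}(\ad Y|_\uf)$.

The torus $\uA_Z=\uA/(\uA\cap\uH)$ acts on $\uZ^\circ$ from the right by $(qz_0)a=qaz_0$. We write $R(a)f(x)=f(xa)$. We also regard $\uA_Z$ as the subvariety $\uA\cdot z_0$. Its $2$-torsion subgroup $F\subset X$ meets every open $P$-orbit, and hence every $G$-orbit. Note that $xa=ax$ for $x\in F$ and $a\in\exp\af_Z$.

We have $\af_Z^-=\{Y\in\af_Z\mid\alpha(Y)\le0,\ \alpha\in S\}$, and $W_Z$ is generated by the reflections in the elements of $S$. Let $W_I$ be generated by the reflections in $I$. Put
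$$\af_I^\reg:=\{\lambda\in\af_I\mid\text{the stabilizer of $\lambda$ in $W_Z$ is }W_I\}\,.$$
This is the complement in $\af_I$ of finitely many hyperplanes, and it contains $\af_I^{--}$. Its connected components, the \emph{chambers} of $\af_I$, are the sets $w^{-1}\af_J^{--}$ with $w\in W(J,I)$. A chamber meets every $W_Z$-orbit at most once.

The boundary degeneration $\uZ_I$ is again unimodular and real spherical, and $X_I=\uZ_I(\R)$. Its open $\uP$-orbit is identified with $\uZ^\circ$, its set of spherical roots is $I$, and its boundary degenerations are the $\uZ_J$ with $J\subset I$. Further $\uZ_S=\uZ$. The right action of $A_I$ extends to a free and proper action on $X_I$ which commutes with $G$, and $\Rc(a)=a^{-\rho}R(a)$. All $\uZ_I$ are quasi-affine \cite[Lemma 12.7]{DKKS}.

Let $H_z$ be the stabilizer of $z\in X$ in $G$. For $x\in F$ let $\hf_{x,I}$ be the stabilizer in $\gf$ of $x$ regarded as a point of $X_I$. It is normalized by $\af_I$, and
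\begin{equation}\label{limit}
\hf_{x,I}=\lim_{t\to\infty}e^{t\ad Y}\hf_x\quad(Y\in\af_I^{--}),\qquad \hf_{x,I}+\qf=\gf,\qquad\hf_{x,I}\cap\qf=\lf\cap\hf\,.
\end{equation}

\subsection{Compactification}\label{subs compact}
By \cite[Sect.~7]{KK} and \cite[Sect.~3]{DKKS} there is a smooth $\uG$-variety over $\R$ which contains $\uZ$ as an open orbit and has a compact set of real points. It is covered by the $\uG$-translates of finitely many affine open sets, which we call \emph{charts}. The set of real points of a chart is
$$U\times(M\times_{\hat M_H}\R^r),\qquad r=\dim\af_Z\,,$$
where $\hat M_H\subset M$ is a closed subgroup acting on $\R^r$ by sign changes. Here $(\R^\times)^r$ is identified with $\uA_Z(\R)$ by a basis $\psi_1,\dots,\psi_r$ of the character group, for which the cone $\{\psi_1\le0,\dots,\psi_r\le 0\}$ lies in $\af_Z^-$. A point $(u,[m,b])$ belongs to $X$ if and only if $b\in(\R^\times)^r$, and then it equals $umb$.

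\subsection{Constant terms}\label{subs ct}
Let $V$ be an irreducible Harish-Chandra module with smooth completion $V^\infty$ and infinitesimal character $\chi_V\in\jf_\C/W_\jf$. Put
$$\ell_V:=|\im\chi_V|\,.$$
Let $\A(V)$ be the finite dimensional space of continuous $G$-maps $\eta:V^\infty\to C^\infty(X)$, written $v\mapsto m_{v,\eta}$. We call them \emph{functionals}, since they amount to one invariant distribution vector for each $G$-orbit. A functional $\eta$ is \emph{tempered} if, for some $n$ and some continuous seminorm $p$,
$$|m_{v,\eta}(x\exp Y)|\le e^{\rho(Y)}(1+|Y|)^np(v)\qquad(x\in F,\ Y\in\af_Z^-,\ v\in V^\infty)\,.$$
The tempered functionals form a subspace $\Tc(V)$.

The constant term is a linear map $\eta\mapsto\eta^I$ from $\Tc(V)$ to the tempered functionals for $X_I$, with $\eta^S=\eta$. It has the following properties, see \cite{DKS} and \cite[Th.~7.1, Th.~7.5, Lemma 10.1]{DKKS}.

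\begin{enumerate}
\item[(C1)] For $Y\in\af_I^{--}$ there are $\tau>0$ and a continuous seminorm $p$ such that for $x\in F$, $t\ge0$ and $v\in V^\infty$
$$|m_{v,\eta}(x\exp tY)-m_{v,\eta^I}(x\exp tY)|\le e^{t\rho(Y)-\tau t}p(v)\,.$$
\item[(C2)] One has a finite sum $\eta^I=\sum_{\lambda\in\af_I}\eta^{I,\lambda}$, where $\eta^{I,\lambda}$ is a generalized eigenvector of $\Rc(\exp Y)$ with eigenvalue $e^{i\la\lambda,Y\ra}$ for all $Y\in\af_I$. If $\eta^{I,\lambda}\neq0$, then $\lambda$ is the orthogonal projection to $\af_I$ of $-\im\chi$ for some $\chi\in\chi_V$. In particular $|\lambda|\le\ell_V$.
\item[(C3)] $(\eta^I)^J=\eta^J$ for $J\subset I$.
\end{enumerate}

An exponential polynomial with purely imaginary exponents which tends to $0$ vanishes identically. Therefore $\eta^I$ is the only functional for $X_I$ which satisfies (C1) and has a decomposition as in (C2). It follows that the constant term maps for $X_I$ commute with $A_I$. We call $\lambda$ \emph{full} for $V$ if $|\lambda|=\ell_V$.

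\subsection{The Bernstein morphism}\label{subs bernstein}
For $\pi\in\hat G$ let $\Hc_\pi$ be the Hilbert space and $V_\pi$ the Harish-Chandra module. Let $\mu$ be a Plancherel measure for $X$. We use the following results of \cite{DKKS}, summed over the $G$-orbits in $X$ as in \cite[Sect.~11.3]{DKKS}. Statements about $\pi$ hold outside a single null set.

\begin{enumerate}
\item[(B1)] $L^2(X)\simeq\int^\oplus_{\hat G}\Hc_\pi\otimes\M_\pi\,d\mu(\pi)$, with Hilbert spaces $\M_\pi\subset\Tc(V_\pi)$ \cite[Sect.~6]{DKKS}.
\item[(B2)] The spaces $\M_\pi^{I,\lambda}:=\{\eta^{I,\lambda}\mid\eta\in\M_\pi\}$ carry inner products for which
$$L^2(X_I)\simeq\int^\oplus_{\hat G}\Hc_\pi\otimes\bigoplus_{\lambda\in\af_I}\M_\pi^{I,\lambda}\,d\mu(\pi)\,,$$
with $\Rc(\exp Y)$ acting on $\M_\pi^{I,\lambda}$ by $e^{i\la\lambda,Y\ra}$. The map $\sr_{I,\lambda}:\M_\pi\to\M_\pi^{I,\lambda}$, $\eta\mapsto\eta^{I,\lambda}$, is a surjective partial isometry \cite[Th.~9.5, Th.~9.6]{DKKS}.
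\item[(B3)] The subspace $\Lc_I\subset L^2(X_I)$ corresponds to the spaces
$$\Nc_\pi^{I,\lambda}:=\{\xi\in\M_\pi^{I,\lambda}\mid\xi^J=0\text{ for all }J\subsetneq I\}\,,$$
and $B_I$ is the decomposable operator given on $\Hc_\pi\otimes\Nc_\pi^{I,\lambda}$ by $1\otimes\sr_{I,\lambda}^*$ \cite[Sect.~10.3, Sect.~11]{DKKS}.
\end{enumerate}

\section{Orbits of split one-parameter subgroups}\label{sec orbits}

In this section we fix arbitrary elements $z\in X$ and $Y\in\af$, put $a_t=\exp(tY)$, and follow the curve $a_tz$ as $t\to\infty$.

Let $\gf_j$ be the eigenspace of $\ad Y$ for the eigenvalue $j\in\R$. The limit
$$\hf_\infty:=\lim_{t\to\infty}\Ad(a_t)\hf_z$$
is the graded subalgebra associated with the filtration of $\hf_z$ by the spaces $\hf_z\cap\gf_{\le j}$. It is unimodular, since $\hf_z$ is. Put
$$d_j:=\dim\gf_j,\qquad h_j:=\dim(\hf_\infty\cap\gf_j),\qquad\delta:=\frac12\sum_{j>0}j\,(d_j-h_j-h_{-j})\,.$$

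\subsection{A normal form}
A smooth curve $c_t$ in a manifold, defined for large $t$, is said to \emph{settle} at $c_\infty$ if in local coordinates both $c_t-c_\infty$ and $\dot c_t$ are $O(e^{-\tau t})$ for some $\tau>0$. Smooth maps preserve this property.

\begin{lemma}\label{lemma normal form}
There exist $I\subset S$, $Y'\in\af_I^{--}$, $x\in F$ and a curve $g_t$ in $G$ settling at some $g_\infty$, such that for large $t$
\begin{equation}\label{normal form}
a_tz=g_t\exp(tY')x\,.
\end{equation}
Moreover
\begin{equation}\label{three facts}
\hf_\infty=\Ad(g_\infty)\hf_{x,I},\qquad Y-\Ad(g_\infty)Y'\in\hf_\infty,\qquad\rho(Y')=-\frac12\sum_jjh_j\,.
\end{equation}
\end{lemma}

\begin{proof}
Choose $t_n\to\infty$ such that $a_{t_n}z$ converges in the compactification. Since $G$ is Zariski dense in $\uG$, some $g\in G$ has the property that $g^{-1}$ moves the limit into a chart. Put $\gamma_t=g^{-1}a_tz$.

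The map $a\mapsto g^{-1}az$ is a morphism on the split torus $\uA$, and the preimage of the chart is Zariski open and contains some $a_{t_n}$. A regular function on $\uA$ restricts along $a_t$ to a finite sum $\sum c_ke^{ty_k}$ with $y_k\in\R$. Such a sum is either identically zero or non-zero for all large $t$. Hence $\gamma_t$ lies in the chart for large $t$, and for every regular function $f$ on the chart $f(\gamma_t)$ is a quotient of two such sums. Unless it vanishes identically, it is thus of the form
\begin{equation}\label{exp form}
f(\gamma_t)=e^{ty}c_t\,,
\end{equation}
with $y\in\R$ and with $c_t$ settling at a non-zero number. As $f(\gamma_{t_n})$ converges, we have $y\le0$. The chart is affine, so $\gamma_t$ settles at a point of it.

Using a local section of $M\to M/\hat M_H$ we write $\gamma_t=u_tm_tb_t$, where $u_t\in U$ and $m_t\in M$ settle and $b_t\in\uA_Z(\R)$. The squares of the coordinates of $b_t$ are values of regular functions on the chart. By \eqref{exp form} they equal $e^{2ty_i}c_{i,t}$ with $y_i\le0$. Define $Y'\in\af_Z^-$ by $\psi_i(Y')=y_i$, and let $\af_I^{--}$ be the face which contains it. Then $b_t=b_t'\exp(tY')x$ with a fixed $x\in F$ and a curve $b_t'$ which settles in $\exp\af_Z$. This proves \eqref{normal form} with $g_t=gu_tm_tb_t'$.

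The first assertion in \eqref{three facts} follows from \eqref{normal form} and \eqref{limit}. Differentiation of \eqref{normal form} gives
$$Y-\dot g_tg_t^{-1}-\Ad(g_t)Y'\in\Ad(a_t)\hf_z\,,$$
and the second assertion follows in the limit. Since $\hf_\infty$ is unimodular, the trace $\sum jh_j$ of $\ad Y$ on $\hf_\infty$ then equals the trace of $\ad Y'$ on $\hf_{x,I}$. The latter is $-2\rho(Y')$, because $Y'$ centralizes $\lf\cap\hf$ and $\hf_{x,I}/(\lf\cap\hf)\simeq\gf/\qf$.
\end{proof}

\subsection{The speed of escape}
We call $Y$ \emph{antidominant} if $\alpha(Y)\le0$ for all roots $\alpha$ of $\nf$, that is, if $\pf\subset\gf_{\le0}$.

\begin{prop}\label{prop defect}
Assume that $Y$ is antidominant and orthogonal to $\hf_z\cap\pf$. Then $\delta\ge0$. If $\delta=0$, then $|Y'|\le|Y|$.
\end{prop}

\begin{proof}
We have $(\hf_z\cap\pf)^\perp=\hf_z^\perp+\nf$, so $Y+n\in\hf_z^\perp$ for some $n\in\nf$. We apply $\Ad(a_t)$ and let $t\to\infty$. As $\nf\subset\gf_{\le0}$, we obtain an element
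$$\xi=Y+n_0\in\hf_\infty^\perp,\qquad n_0\in\nf\cap\gf_0\,.$$
For $j\ne0$ the operator $\ad\xi$ is invertible on $\gf_j$. It maps $\hf_\infty\cap\gf_j$ into $\hf_\infty^\perp\cap\gf_j$, which has dimension $d_j-h_{-j}$. Hence $h_j+h_{-j}\le d_j$, and $\delta\ge0$.

Assume now $\delta=0$. Then $h_j+h_{-j}=d_j$ for all $j\ne0$, and therefore
$$[\hf_\infty,\xi]+(\hf_\infty^\perp\cap\gf_0)=\hf_\infty^\perp\,.$$
Let $H_\infty$ be the connected group with Lie algebra $\hf_\infty$. It follows that $\Ad(H_\infty)(\hf_\infty^\perp\cap\gf_0)$ contains a neighborhood of $\xi$ in $\hf_\infty^\perp$.

By Chevalley's restriction theorem there is a polynomial $q(E,s)$ on $\gf_\C\times\C$, invariant under $\uG$ in the first variable, with
$$q(E,s)=\prod_{w\in W_\jf}\big(s-\kappa(wE,Y)\big)\qquad(E\in\jf_\C)\,.$$
Put $\varphi(E):=q(E,\kappa(E,Y))$. This polynomial is invariant under the centralizer of $Y$ and vanishes on $\jf_\C$, so it vanishes on $\gf_0$. Its restriction to $\hf_\infty^\perp$ is $H_\infty$-invariant, since $\Ad(H_\infty)Y\subset Y+\hf_\infty$. Hence $\varphi$ vanishes on an open subset of $\hf_\infty^\perp$, and thus on all of $\hf_\infty^\perp$.

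Now $Y'$ is orthogonal to $\hf_{x,I}\cap\qf=\lf\cap\hf$. Hence $Y'+u\in\hf_{x,I}^\perp$ for some $u\in\uf$. Put $E=\Ad(g_\infty)(Y'+u)$. By \eqref{three facts} we have $E\in\hf_\infty^\perp$ and
$$\kappa(E,Y)=\kappa(Y'+u,Y')=|Y'|^2\,.$$
Invariant polynomials take the same values at $E$ and at $Y'$. Thus $\varphi(E)=0$ means that $|Y'|^2=\la wY',Y\ra$ for some $w\in W_\jf$. The Cauchy--Schwarz inequality gives $|Y'|\le|Y|$.
\end{proof}

\section{Non-vanishing of constant terms}

The purpose of this section is to prove the following theorem.

\begin{theorem}\label{thm nonvanishing}{\rm (Non-vanishing)}
Let $V$ be irreducible and unitarizable, let $0\ne\eta\in\Tc(V)$, and let $\e\in\{1,-1\}$. Then there exist $I\subset S$ and a full $\lambda\in\e\,\af_I^{--}$ with $\eta^{I,\lambda}\ne0$.
\end{theorem}

We prepare the proof with two lemmas on the principal series.

\subsection{Principal series}
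For $\sigma\in\hat M$ and $\nu\in\af_\C$ let $\Ic(\sigma,\nu)$ be the left regular representation on the smooth functions $v:G\to V_\sigma$ with
$$v(gman)=a^{-\nu-\rho_P}\sigma(m)^{-1}v(g)\,.$$
These are the sections of a vector bundle $\mathcal V$ on $G/P$. We regard $\bar N$ as an open subset of $G/P$, and $C_c^\infty(\bar N,V_\sigma)$ as a subspace of $\Ic(\sigma,\nu)$.

\begin{lemma}\label{lemma ps}
For $V$ and $\e$ as in the theorem there is a continuous surjective $G$-map $\Ic(\sigma,\nu)\to V^\infty$ such that $Y:=-\e\im\nu$ is antidominant. Moreover $|Y|=\ell_V$ and $\la\re\nu,Y\ra=0$.
\end{lemma}

\begin{proof}
By Casselman's subrepresentation theorem and the Casselman--Wallach theorem \cite{BK}, $V^\infty$ is a quotient of some $\Ic(\sigma,\nu)$. If $\alpha$ is a simple root with $\la\im\nu,\alpha\ra\ne0$, then the standard intertwining operator gives an isomorphism $\Ic(\sigma,\nu)\simeq\Ic(s_\alpha\sigma,s_\alpha\nu)$, see \cite[Prop.~B.1]{KKOS}. Finitely many such reflections make $-\e\im\nu$ antidominant.

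The infinitesimal character of $V$ is represented by $\chi_\sigma+\nu$ with $\chi_\sigma\in i\tf$. Hence $|Y|=\ell_V$. As $V$ is unitarizable, the Casimir element acts on it by a real scalar. Therefore $\kappa(\nu,\nu)$ is real, which is the last assertion.
\end{proof}

The next lemma is a standard consequence of Bruhat theory.

\begin{lemma}\label{lemma bruhat}
Let $\theta$ be a continuous $H_z$-invariant linear form on $\Ic(\sigma,\nu)$. Assume that the orbit $\Oc=H_zP/P$ is an open subset of the support of $\theta$. Then:
\begin{enumerate}
\item $\im\nu$ is orthogonal to $\hf_z\cap\pf$.
\item There are a neighborhood $\U$ of $1$ in $\bar N$, a function $\Phi\in C^\infty(\U,V_\sigma)$ and a positive smooth density $\omega$ on $\Oc\cap\U$ such that
$$\theta(\phi\Phi)=\int_{\Oc\cap\U}\phi\,\omega\qquad(\phi\in C_c^\infty(\U))\,.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Near $\Oc$ the distribution $\theta$ is supported on $\Oc$. By invariance its transversal order $k$ is constant along $\Oc$. Its transversal symbol is a non-zero $H_z$-invariant generalized section of the homogeneous vector bundle
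$$\operatorname{Sym}^k(N_\Oc)\otimes\mathcal V^*\otimes\operatorname{Dens}(\Oc)\,,$$
where $N_\Oc$ is the normal bundle. Such a section is smooth and vanishes nowhere. Its value at the base point is fixed by $H_z\cap P$.

The group $H_z\cap P$ is algebraic, so its Lie algebra is spanned by elliptic, nilpotent and hyperbolic elements. The linear form $\kappa(\im\nu,\cdot)$ on $\pf$ factors through $\pf\to\af$, and hence kills elliptic and nilpotent elements. A hyperbolic element $E$ acts on the above fiber with eigenvalues in $-\kappa(\nu,E)+\R$. Since there is a fixed vector, $\kappa(\im\nu,E)=0$. This proves (1).

For (2) choose coordinates $(s,y)$ near $1$ with $\Oc=\{y=0\}$. Then
$$\theta(v)=\sum_{|\beta|\le k}\theta_\beta\big(\partial_y^\beta v(\cdot,0)\big)\,.$$
The $\theta_\beta$ with $|\beta|=k$ are smooth $V_\sigma^*$-valued functions of $s$, and one of them does not vanish at the origin. For this $\beta$ choose a smooth $V_\sigma$-valued function $e(s)$ with $\theta_\beta(s)(e(s))=1$ near the origin. Then $\Phi(s,y)=y^\beta e(s)$ satisfies $\theta(\phi\Phi)=\beta!\int\phi(s,0)\,ds$.
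\end{proof}

\subsection{Proof of Theorem \ref{thm nonvanishing}}
If $\ell_V=0$, we take $I=S$ and $\lambda=0$, by (C2). Assume $\ell_V>0$, and choose $\Ic(\sigma,\nu)$ and $Y$ as in Lemma \ref{lemma ps}. We denote a vector of $\Ic(\sigma,\nu)$ and its image in $V^\infty$ by the same letter.

For some $z\in X$ the linear form $\theta(v):=m_{v,\eta}(z)$ is non-zero. The group $H_z$ has finitely many orbits on $G/P$ by \cite{KS}, so one of them is an open subset of the support of $\theta$. After moving $z$ within its $G$-orbit we may assume that this is $\Oc=H_zP/P$. We now use the notation of Section \ref{sec orbits} for $z$ and $Y$. By Lemma \ref{lemma bruhat}(1), Proposition \ref{prop defect} applies.

\smallskip
\emph{Step 1: Test vectors.} Note that $\bar\nf\subset\gf_{\ge0}$. Shrinking $\U$, we may take it to be the exponential of a ball in $\bar\nf$, for a Euclidean norm in which the eigenspaces of $\ad Y$ are orthogonal. Then $a_t^{-1}\U a_t\subset\U$ for $t\ge0$. Fix $\phi\in C_c^\infty(\U)$ with $\phi\ge0$ and $\phi=1$ near $1$. Define
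$$v_t(\bar n):=\phi(\bar n)\Phi(a_t^{-1}\bar na_t)\,.$$
On $\bar\nf$ the operators $\Ad(a_t^{-1})$ converge at an exponential rate. Hence $v_t$ converges in $\Ic(\sigma,\nu)$, at an exponential rate in each continuous seminorm. Further
$$v_t(a_t\bar n)=a_t^{-\nu-\rho_P}\phi(a_t\bar na_t^{-1})\Phi(\bar n)\,.$$
By Lemma \ref{lemma ps} we have $a_t^{-\nu}=e^{i\e t|Y|^2}$. Thus Lemma \ref{lemma bruhat}(2) gives
\begin{equation}\label{value}
m_{v_t,\eta}(a_tz)=e^{i\e t|Y|^2}\,e^{-t\rho_P(Y)}\int_{\Oc\cap\U}\phi(a_t\bar na_t^{-1})\,\omega(\bar n)\,.
\end{equation}

\smallskip
\emph{Step 2: A lower bound.} Recall that $\hf_z\cap\pf\subset\gf_{\le0}$. We can therefore choose a basis $E_1,\dots,E_d$ of $\hf_z$ modulo $\hf_z\cap\pf$ with $E_i\in\gf_{\le j_i}$, where $j_i\ge0$ and $\sum_ij_i=\sum_{j>0}jh_j$. Define $\bar n(s)\in\bar N$ for small $s\in\R^d$ by
$$\bar n(s)P=\exp\Big(\sum_is_iE_i\Big)P\,.$$
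This is a local parametrization of $\Oc$. If $|s_i|\le c_0e^{-tj_i}$ for all $i$, then $\sum s_i\Ad(a_t)E_i=O(c_0)$, uniformly for $t\ge0$. For $c_0$ small it follows that $\phi(a_t\bar n(s)a_t^{-1})=1$. The integral in \eqref{value} is thus at least a positive constant times $\exp(-t\sum_{j>0}jh_j)$.

We have $-\rho_P(Y)=\frac12\sum_{j>0}jd_j$. By \eqref{three facts} also $-\rho(Y')=\frac12\sum_{j>0}j(h_j-h_{-j})$. Altogether
\begin{equation}\label{lower}
e^{-t\rho(Y')}m_{v_t,\eta}(a_tz)=e^{i\e t|Y|^2}b(t),\qquad b(t)\ge c\,e^{t\delta}\,,
\end{equation}
with a real function $b$ and a constant $c>0$.

\smallskip
\emph{Step 3: Comparison with the constant term.} By \eqref{normal form} we have $m_{v_t,\eta}(a_tz)=m_{v_t',\eta}(x\exp tY')$ with $v_t':=g_t^{-1}v_t$. These vectors converge in $V^\infty$ at an exponential rate to some $v'$. By (C1) we may replace $\eta$ by $\eta^I$, and by (C2) we may then replace $v_t'$ by $v'$. Each time the error, multiplied by $e^{-t\rho(Y')}$, tends to $0$. Hence
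\begin{equation}\label{exp poly}
b(t)=\sum_{\lambda:\ \eta^{I,\lambda}\ne0}p_\lambda(t)\,e^{it(\la\lambda,Y'\ra-\e|Y|^2)}+o(1)
\end{equation}
with polynomials $p_\lambda$. In particular $b$ grows at most polynomially. Then \eqref{lower} and Proposition \ref{prop defect} give $\delta=0$ and $|Y'|\le|Y|$.

We claim that one of the frequencies in \eqref{exp poly} is zero. For $y\ne0$, taking the running mean over intervals of length $2\pi/|y|$ lowers the degree of the coefficient of $e^{ity}$, and it raises no other degree. If all frequencies were non-zero, finitely many such operations would annihilate the sum in \eqref{exp poly}. This contradicts $b\ge c$.

Hence there is a $\lambda$ with $\eta^{I,\lambda}\ne0$ and $\la\e\lambda,Y'\ra=|Y|^2$. Since $|\lambda|\le\ell_V=|Y|$ and $|Y'|\le|Y|$, equality holds in the Cauchy--Schwarz inequality. Thus $|\lambda|=\ell_V$ and $\e\lambda=Y'\in\af_I^{--}$.\qed

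\subsection{Twisted discrete series}
According to \cite[Th.~1.1]{KKOS} there is a $W_\jf$-invariant lattice in $\jf$ which contains the real parts of the infinitesimal characters of all twisted discrete series for $X_I$. We obtain the imaginary parts.

\begin{cor}\label{cor td}
If $V$ occurs discretely in $L^2(X_I,\lambda)$, then $\chi_V$ has a representative $\chi_0-i\lambda$ with $\chi_0$ in this lattice.
\end{cor}

\begin{proof}
The corresponding functional for $X_I$ is tempered, and its constant terms for $J\subsetneq I$ vanish, see \cite{DKS} and \cite[Ex.~7.2(b)]{DKKS}. Theorem \ref{thm nonvanishing} for $X_I$ shows that $\lambda$ is full. The projection in (C2) therefore preserves the length of $\im\chi$, so $\lambda=-\im\chi$.
\end{proof}

\section{Invariant differential operators}

Two full exponents for $V$ are conjugate under $W_\jf$, but they need not be conjugate under $W_Z$. In this section we separate the $W_Z$-orbits, and we find the kernel of $\eta\mapsto\eta^{I,\lambda}$.

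\subsection{Knop's operators}
Let $\uB\subset\uP$ be a Borel subgroup whose Lie algebra contains $\jf_\C$. A rational function $f\neq 0$ on $\uZ$ has \emph{weight} $\chi$ if $f(bz)=\chi(b)f(z)$ for $b\in\uB$. Let $\cf\subset\jf$ be the real span of all weights. It contains $\af_Z$. The little Weyl group $\uW$ of the complex variety $\uZ$ is a finite reflection group on $\cf$. We use two facts about it, neither of which requires $\uZ$ to be spherical.

\begin{enumerate}
\item[(K1)] There are a vector $\rho_0\in\cf$ and an injective algebra homomorphism $p\mapsto D(p)$ from $\C[\cf_\C]^{\uW}$ to the $\uG$-invariant algebraic differential operators on $\uZ$, such that
\begin{equation}\label{knop}
D(p)f=p(\chi+\rho_0)f
\end{equation}
for every $f\in\C[\uZ]$ of weight $\chi$. The image contains the operators which come from the center $\mathcal Z(\gf)$ of the enveloping algebra. This is Knop's Harish-Chandra homomorphism \cite{Kn2} for the quasi-affine variety $\uZ$.
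\item[(K2)] The cone $\af_Z^-$ is the intersection of $\af_Z$ with a closed chamber of $\uW$, and every element of $W_Z$ is the restriction of an element of $\uW$, see \cite{Kn1} and \cite[Sect.~9]{KK}. Consequently a $\uW$-orbit which meets $\af_Z$ meets it in exactly one $W_Z$-orbit.
\end{enumerate}

On a quasi-affine variety a differential operator is determined by its action on the regular functions. By \eqref{knop}, $D(p)$ is a scalar on each isotypic component of $\C[\uZ]$. Hence it commutes with every invariant algebraic differential operator.

An element of $\mathcal Z(\gf)$ with Harish-Chandra image $\gamma\in\C[\jf_\C]^{W_\jf}$ acts as $D(p)$ with
\begin{equation}\label{center}
p(\Lambda)=\gamma(-\Lambda+\rho_1)\,,
\end{equation}
where $\rho_1\in\jf$ is a fixed real vector. Since $\C[\jf_\C]$ is integral over $\C[\jf_\C]^{W_\jf}$, every $D(p)$ is integral over the image of $\mathcal Z(\gf)$.

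\subsection{Passage to the boundary degenerations}
Let $\D$ be the algebra of algebraic differential operators on $\uZ^\circ$. It has no zero divisors. It is graded by the characters of $\uA_Z$: we write $D=\sum_\beta D_\beta$ with $R(a)D_\beta R(a)^{-1}=a^\beta D_\beta$. Let $\D_-$ be the subalgebra of those $D$ for which all $\beta$ with $D_\beta\neq 0$ are non-positive on $\af_Z^-$. For $D\in\D_-$ put
$$D^I:=\sum_{\beta|_{\af_I}=0}D_\beta=\lim_{t\to\infty}R(\exp tY)DR(\exp tY)^{-1}\qquad(Y\in\af_I^{--})\,.$$
The map $D\mapsto D^I$ is an algebra homomorphism.

Let $L_E$ be the vector field of $E\in\gf$ on $\uZ$. Its value at $qaz_0$ is found by projecting $\Ad(q)^{-1}E$ to $\qf/(\lf\cap\hf)$ along $\Ad(a)\hf$. Hence \eqref{limit} shows that $L_E\in\D_-$, and that $L_E^I$ is the vector field of $E$ on $\uZ_I$.

\begin{lemma}\label{lemma degenerate}
Let $p\in\C[\cf_\C]^{\uW}$.
\begin{enumerate}
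\item $D(p)\in\D_-$, and $D(p)^I$ extends to a $\uG$-invariant operator on $\uZ_I$ which commutes with $A_I$.
\item $D(p)^If=p(\chi+\rho_0)f$ for every $f\in\C[\uZ_I]$ of weight $\chi$.
\item If $\eta\in\Tc(V)$, then $D(p)\eta\in\Tc(V)$ and $(D(p)\eta)^I=D(p)^I\eta^I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $D=D(p)$. We have an equation $D^n+C_1D^{n-1}+\dots+C_n=0$ with all $C_i$ in the image of $\mathcal Z(\gf)$, hence in $\D_-$. Fix $Y\in\af_Z^-$ and grade $\D$ by the real numbers $\beta(Y)$. If the top component of $D$ had positive degree, its $n$-th power would be the top component of the left side. This is impossible, as $\D$ has no zero divisors. Thus $D\in\D_-$. Now $D^I$ commutes with all $L_E^I$. It is therefore a $\uG$-invariant rational operator on the homogeneous space $\uZ_I$, and hence regular. It commutes with $A_I$ by definition.

(2) We regard $f$ as a rational function on $\uZ$. Since $\uZ$ is quasi-affine, $f=f_1/f_2$ with $\uB$-eigenfunctions $f_1,f_2\in\C[\uZ]$. Formula \eqref{knop} holds for $f_1f_2^n$ with $n\ge0$. After division by $f_1f_2^n$ both sides are polynomial in $n$, so it also holds for $n=-1$. Further $f$ is $\uU$-invariant and $\af_Z$ is central in $\lf$, which gives
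\begin{equation}\label{right weight}
R(\exp Y)f=e^{\la\chi,Y\ra}f\qquad(Y\in\af_Z)\,.
\end{equation}
Hence $D^If=Df$.

(3) Let $x\in F$. As $\qf$ spans the tangent space at $x$, there are $u_\beta$ in the enveloping algebra of $\qf$ with $D_\beta f(x)=L_{u_\beta}f(x)$ for all smooth $f$. The $L_{u_\beta}$ commute with the right action. Hence for $a\in\exp\af_Z$
$$m_{v,D\eta}(xa)=\sum_\beta a^\beta m_{u_\beta v,\eta}(xa),\qquad m_{v,D^I\eta^I}(xa)=\sum_{\beta|_{\af_I}=0}a^\beta m_{u_\beta v,\eta^I}(xa)\,.$$
By (1) the first formula shows that $D\eta$ is tempered. Together the two formulas show that $D^I\eta^I$ satisfies (C1) for $D\eta$. Since $D^I$ commutes with $A_I$, the uniqueness of the constant term completes the proof.
\end{proof}

The finite dimensional space $\Tc(V)$ is thus the direct sum of generalized eigenspaces $\Tc(V)_\Lambda$, $\Lambda\in\cf_\C/\uW$, where $D(p)$ has the eigenvalue $p(\Lambda)$.

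\begin{lemma}\label{lemma exponents}
Let $\eta\in\Tc(V)_\Lambda$. If $\eta^{I,\lambda}\ne0$ and $\lambda$ is full, then $\lambda\in\uW\cdot\im\Lambda$.
\end{lemma}

\begin{proof}
For $Y\in\af_I$ let $R_Y$ be the vector field of the right action on $\uZ_I$. Define $\uW$-invariant polynomials $p_k$ by
$$\prod_{w\in\uW}\big(s-\kappa(w\Lambda',Y)\big)=\sum_kp_k(\Lambda')s^k\qquad(\Lambda'\in\cf_\C)\,.$$
By Lemma \ref{lemma degenerate}(2) and \eqref{right weight}, the invariant operator $\sum_kD(p_k)^I(R_Y+\la\rho_0,Y\ra)^k$ annihilates all $\uB$-eigenfunctions in $\C[\uZ_I]$. Hence it annihilates $\C[\uZ_I]$, and is zero.

By Lemma \ref{lemma degenerate}(3), $\eta^{I,\lambda}$ is a joint generalized eigenvector of the $D(p_k)^I$ and $R_Y$, with eigenvalues $p_k(\Lambda)$ and $\rho(Y)+i\la\lambda,Y\ra$. Therefore
$$\rho(Y)+\la\rho_0,Y\ra+i\la\lambda,Y\ra=\kappa(w\Lambda,Y)$$
for some $w\in\uW$. A vector space is not a finite union of proper subspaces, so one $w$ serves for all $Y$. Taking imaginary parts, we see that $\lambda$ is the orthogonal projection of $w\im\Lambda$ to $\af_I$. By \eqref{center} we have $|\im\Lambda|=\ell_V=|\lambda|$. Hence $\lambda=w\im\Lambda$.
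\end{proof}

\subsection{The kernel of the constant term}
Let $V$ be irreducible and unitarizable. If $\Tc(V)_\Lambda\ne0$, then $\uW\cdot\im\Lambda$ meets $\af_Z$ by Theorem \ref{thm nonvanishing} and Lemma \ref{lemma exponents}. By (K2) the intersection is a single $W_Z$-orbit $o$, and its elements are full. Collecting the $\Lambda$ with the same $o$ we obtain a decomposition
$$\Tc(V)=\bigoplus_{o\in\af_Z/W_Z}\Tc(V)_o,\qquad\eta=\sum_o\eta_o\,.$$

\begin{theorem}\label{thm kernel}
Let $\lambda\in\af_I^\reg$ be full, let $o=W_Z\lambda$, and let $\eta\in\Tc(V)$. Then $\eta^{I,\lambda}=(\eta_o)^{I,\lambda}$, and
\begin{equation}\label{equiv}
\eta^{I,\lambda}=0\iff\eta_o=0\,.
\end{equation}
\end{theorem}

\begin{proof}
The first assertion follows from Lemma \ref{lemma exponents}. It implies ``$\Leftarrow$'' in \eqref{equiv}.

Assume next that $\lambda\in\e\,\af_I^{--}$ with $\e=\pm1$, and that $\eta_o\ne0$. Theorem \ref{thm nonvanishing} gives $I'$ and a full $\lambda'\in\e\,\af_{I'}^{--}$ with $(\eta_o)^{I',\lambda'}\ne0$. By Lemma \ref{lemma exponents} we have $\lambda'\in o$. Since $\e\,\af_Z^-$ is a fundamental domain for $W_Z$, it follows that $\lambda'=\lambda$ and $I'=I$. This proves \eqref{equiv} for such $\lambda$. In particular we have shown:

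\smallskip
$(*)$ \emph{If $\lambda\in-\af_I^{--}$ and $\lambda'\in\af_{I'}^{--}$ are full and conjugate under $W_Z$, then $\eta^{I,\lambda}=0$ if and only if $\eta^{I',\lambda'}=0$.}
\smallskip

For general $\lambda$ we use induction on the number $n(\lambda)$ of reflection hyperplanes of $W_Z$ which strictly separate $\lambda$ from the interior of $\af_Z^-$. If $n(\lambda)=0$, then $\lambda\in\af_I^{--}$ and we are done. Otherwise $\alpha(\lambda)>0$ for some $\alpha\in S\setminus I$. Put $J=I\cup\{\alpha\}$, let $w_J$ be the longest element of $W_J$, and set
$$\lambda':=w_J\lambda,\qquad I':=\{\beta\in J\mid\beta(\lambda')=0\}\,.$$
The stabilizer of $\lambda'$ is $w_JW_Iw_J^{-1}=W_{I'}$, so $\lambda'\in\af_{I'}^\reg$. The element $w_J$ permutes the positive roots outside the span of $J$, and all roots in $J$ are non-positive on $\lambda'$. Hence $n(\lambda')<n(\lambda)$.

The space $X_J$ has the spherical roots $J$ and the little Weyl group $W_J$. Relative to $X_J$, the point $-\lambda$ lies in the open face of the compression cone indexed by $I$, and $\lambda'$ lies in the one indexed by $I'$. We apply $(*)$ to $X_J$ and the tempered functional $\eta^J$. By (C3) we find that $\eta^{I,\lambda}=0$ if and only if $\eta^{I',\lambda'}=0$. The induction hypothesis now gives \eqref{equiv}.
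\end{proof}

\section{Scattering operators}

We now combine Theorem \ref{thm kernel} with the Maass--Selberg relations (B2). An element of $\af_Z$ is called full for $\pi$ if it is full for $V_\pi$.

\subsection{The multiplicity spaces}
Put $\M_{\pi,o}:=\M_\pi\cap\Tc(V_\pi)_o$.

\begin{lemma}\label{lemma orthogonal}
For almost all $\pi$ the space $\M_\pi$ is the orthogonal direct sum of the $\M_{\pi,o}$.
\end{lemma}

\begin{proof}
Let $D=D(p)$, and let $D^\dagger$ be its formal adjoint for the invariant measure. Writing $D$ in terms of rational functions and the vector fields $L_E$, we see that $D^\dagger$ has rational coefficients. It commutes with $\gf$, so it is an invariant algebraic operator. In particular it commutes with every $D(p')$.

For $\zeta\in\A(V_\pi)$ and $f\in C_c^\infty(X)$ define $\zeta^*f\in\Hc_\pi$ by $\la\zeta^*f,v\ra=\la f,m_{v,\zeta}\ra_{L^2}$. The Fourier transform in (B1) is given by $f\mapsto\sum_j\eta_j^*f\otimes\eta_j$, with $(\eta_j)$ an orthonormal basis of $\M_\pi$.

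Let $f,f'\in C_c^\infty(X)$. The identity $\la TDf,f'\ra=\la Tf,D^\dagger f'\ra$ holds when $T$ is a left translation. Hence it holds for all $T$ in the von Neumann algebra generated by $G$. Since $G$ is of type I, this algebra contains the multiplications by bounded measurable functions of $\pi$. It follows that for almost all $\pi$
\begin{equation}\label{forms}
\sum_j\la(D^\dagger\eta_j)^*f,\eta_j^*f'\ra=\sum_j\la\eta_j^*f,(D\eta_j)^*f'\ra\,.
\end{equation}
By separability and continuity the null set can be chosen independently of $f,f'$.

Let $\zeta_1,\dots,\zeta_n$ be a basis of $\A(V_\pi)$. The closure of $\{(\zeta_k^*f)_k\mid f\in C_c^\infty(X)\}$ is a $G$-invariant subspace of $\Hc_\pi\otimes\C^n$. It is thus of the form $\Hc_\pi\otimes E$, and $E=\C^n$ because the $\zeta_k$ are linearly independent. Hence the sesquilinear forms $\la\zeta_k^*f,\zeta_l^*f'\ra$ are linearly independent, and \eqref{forms} means that
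$$\sum_j\overline{D^\dagger\eta_j}\otimes\eta_j=\sum_j\overline{\eta_j}\otimes D\eta_j\qquad\text{in }\overline{\A(V_\pi)}\otimes\A(V_\pi)\,.$$
This shows that $D$ and $D^\dagger$ preserve $\M_\pi$ and are adjoint to each other on it. We apply this to finitely many generators of $\C[\cf_\C]^{\uW}$. They act on $\M_\pi$ by commuting normal operators, so their joint eigenspaces are orthogonal and span $\M_\pi$.
\end{proof}

\begin{lemma}\label{lemma full}
For almost all $\pi$ the following holds for all $I$ and $\lambda\in\af_I$.
\begin{enumerate}
\item $\M_\pi^{I,\lambda}=0$ unless $\lambda\in\af_I^\reg$.
\item $\Nc_\pi^{I,\lambda}=\M_\pi^{I,\lambda}$ if $\lambda$ is full, and $\Nc_\pi^{I,\lambda}=0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $A_I$ acts freely and properly on $X_I$, the representation $\Rc$ is a multiple of the regular representation. Its spectral projection for the Lebesgue null set $\af_I\setminus\af_I^\reg$ is therefore zero. With (B2) this gives (1).

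Let $0\ne\xi\in\Nc_\pi^{I,\lambda}$. The only non-zero constant term of $\xi$ is $\xi$ itself, with exponent $\lambda$. Theorem \ref{thm nonvanishing} for $X_I$ shows that $\lambda$ is full.

Conversely let $\lambda$ be full and $\xi=\eta^{I,\lambda}$ with $\eta\in\M_\pi$. Suppose that $\xi^{J,\lambda'}\ne0$ for some $J\subsetneq I$ and $\lambda'\in\af_J$. By (C3) and $A_I$-equivariance, $\lambda'$ projects to $\lambda$ and $\xi^{J,\lambda'}=\eta^{J,\lambda'}$. By (C2) we have $|\lambda'|\le|\lambda|$, so $\lambda'=\lambda$. Thus $\lambda'$ is fixed by $W_I$ and does not lie in $\af_J^\reg$. This contradicts (1).
\end{proof}

\begin{prop}\label{prop unitary}
For almost all $\pi$ the following holds. If $\lambda\in\af_I^\reg$ is full and $o=W_Z\lambda$, then $\sr_{I,\lambda}^*$ is a unitary isomorphism
$$\sr_{I,\lambda}^*:\ \Nc_\pi^{I,\lambda}\xrightarrow{\ \sim\ }\M_{\pi,o}\,.$$
For all other $\lambda\in\af_I$ one has $\Nc_\pi^{I,\lambda}=0$.
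\end{prop}

\begin{proof}
By (B2) and Lemma \ref{lemma full}, $\sr_{I,\lambda}^*$ is an isometry of $\Nc_\pi^{I,\lambda}$ onto the orthogonal complement of $\ker\sr_{I,\lambda}$. By Theorem \ref{thm kernel} and Lemma \ref{lemma orthogonal} this complement is $\M_{\pi,o}$. The last assertion is contained in Lemma \ref{lemma full}.
\end{proof}

\subsection{Proof of Theorem \ref{thm planch}}
Every $W_Z$-orbit has exactly one point in $\af_Z^-$, and this point lies in exactly one face $\af_I^{--}\subset\af_I^\reg$. By Proposition \ref{prop unitary} and Lemma \ref{lemma orthogonal} the map
$$\sum\sr_{I,\lambda}^*:\ \bigoplus_{I\subset S}\ \bigoplus_{\lambda\in\af_I^{--}}\Nc_\pi^{I,\lambda}\to\M_\pi$$
is therefore unitary for almost all $\pi$. By (B3) these maps are the fibers of the operator in the theorem.\qed

\subsection{Proof of Theorem \ref{thm scatter}}
Let $\sE_I$ be the spectral measure on $\af_I$ of the representation $\Rc$ on $\Lc_I$. For $w\in W(J,I)$ we define a bounded $G$-operator by
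\begin{equation}\label{def S}
\sS_w:=\sum_C\sE_J(wC)\,B_J^*B_I\,\sE_I(C)\,,
\end{equation}
where $C$ runs through the chambers of $\af_I$.

Fix $\pi$ as in Proposition \ref{prop unitary}, a full $\lambda\in\af_I^\reg$, and put $o=W_Z\lambda$. By that proposition the fiber of $B_J^*B_I$ acts on $\Nc_\pi^{I,\lambda}$ as
\begin{equation}\label{fiber}
\sum_{\lambda'\in o\cap\af_J^\reg}\sr_{J,\lambda'}\sr_{I,\lambda}^*=\sum_{w\in W(J,I)}\sr_{J,w\lambda}\sr_{I,\lambda}^*\,.
\end{equation}
To see the equality, note that $w\lambda\in\af_J^\reg$ holds if and only if $wW_Iw^{-1}=W_J$, that is, $w\af_I=\af_J$. Moreover $w|_{\af_I}$ is determined by $w\lambda$.

A chamber meets $o$ at most once. Hence the fiber of $\sS_w$ on $\Nc_\pi^{I,\lambda}$ is the composition of unitary maps
$$\Nc_\pi^{I,\lambda}\xrightarrow{\ \sr_{I,\lambda}^*\ }\M_{\pi,o}\xrightarrow{\ \sr_{J,w\lambda}\ }\Nc_\pi^{J,w\lambda}\,.$$
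The map $w$ is a bijection between the full elements of $\af_I^\reg$ and those of $\af_J^\reg$. It follows that $\sS_w$ is unitary and has the stated equivariance. Since $\sr_{J,w\lambda}^*\sr_{J,w\lambda}$ is the identity on $\M_{\pi,o}$, we also obtain $B_J\sS_w=B_I$ and (1). Assertion (2) is \eqref{fiber}.

For the uniqueness, observe that an operator with the stated equivariance maps $\sE_I(C)\Lc_I$ into $\sE_J(wC)\Lc_J$. On the latter space $B_J$ is isometric, by Proposition \ref{prop unitary} and Lemma \ref{lemma orthogonal}. Hence the equation $B_J\sS_w=B_I$ determines $\sS_w$ on each $\sE_I(C)\Lc_I$, and these spaces span $\Lc_I$.

By (1) the $\sS_w$ form a unitary representation of the finite groupoid whose arrows from $I$ to $J$ are the elements of $W(J,I)$. The number $c(I)$ is constant on the connected components of this groupoid. Hence the averaging operator $\Pi$ on $\bigoplus_I\Lc_I$, given by
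$$\Pi f:=\frac1{c(I)}\sum_{J\subset S}\ \sum_{w\in W(J,I)}\sS_wf\qquad(f\in\Lc_I)\,,$$
is the orthogonal projection onto the space of invariant families in (4). Let $c$ be the operator which multiplies $\Lc_I$ by $c(I)$. It commutes with $\Pi$, and (2) says that $B^*B=c\,\Pi$.

Therefore $\ker B$ is the image of $1-\Pi$. This image lies in the span of the vectors $f-\sS_wf$, and these vectors lie in $\ker B$. This proves (3). Finally $Bc^{-1/2}$ is a partial isometry with initial projection $\Pi$, and it is surjective by Theorem \ref{thm planch}. Its adjoint is thus an isometry of $L^2(X)$ onto the image of $\Pi$, which is (4).\qed

\begin{rmk}\label{rmk orbit}
Let $Z\subset X$ be a $G$-orbit, and let $\widetilde Z_I\subset X_I$ be the union of the $G$-orbits which point to $Z$ in the sense of \cite[Sect.~5]{DKKS}. Then $X_I$ is the disjoint union of the $\widetilde Z_I$. The morphism $B$ is the direct sum over $Z$ of the Bernstein morphisms $\bigoplus_IL^2(\widetilde Z_I)_{\rm td}\to L^2(Z)$ of \cite[Th.~11.9]{DKKS}. By \eqref{def S} the scattering operators respect this decomposition. Hence Theorems \ref{thm planch} and \ref{thm scatter} hold with $Z$ and $\widetilde Z_I$ in place of $X$ and $X_I$.
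\end{rmk}

\begin{thebibliography}{99}

\bibitem{vdBS} E.~P.~van den Ban and H.~Schlichtkrull, \emph{The Plancherel decomposition for a reductive symmetric space I, II}, Invent. Math. \textbf{161} (2005), 453--566 and 567--628.

\bibitem{BK} J.~Bernstein and B.~Kr\"otz, \emph{Smooth Fr\'echet globalizations of Harish-Chandra modules}, Israel J. Math. \textbf{199} (2014), 45--111.

\bibitem{D1} P.~Delorme, \emph{Formule de Plancherel pour les espaces sym\'etriques r\'eductifs}, Ann. of Math. \textbf{147} (1998), 417--452.

\bibitem{D2} P.~Delorme, \emph{Scattering and a Plancherel formula of spherical varieties for real reductive split groups}, arXiv:2010.10830.

\bibitem{D3} P.~Delorme, \emph{Scattering and a Plancherel formula for real reductive spherical spaces}, arXiv:2305.13867.

\bibitem{DKKS} P.~Delorme, F.~Knop, B.~Kr\"otz and H.~Schlichtkrull, \emph{Plancherel theory for real spherical spaces: Construction of the Bernstein morphisms}, J. Amer. Math. Soc. \textbf{34} (2021), 815--908; arXiv:1807.07541.

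\bibitem{DKS} P.~Delorme, B.~Kr\"otz and S.~Souaifi, with an appendix by R.~Beuzart-Plessis, \emph{The constant term of tempered functions on a real spherical space}, Int. Math. Res. Not. IMRN (2022); arXiv:1702.04678.

\bibitem{HC} Harish-Chandra, \emph{Harmonic analysis on real reductive groups III. The Maass--Selberg relations and the Plancherel formula}, Ann. of Math. \textbf{104} (1976), 117--201.

\bibitem{Kn1} F.~Knop, \emph{The asymptotic behavior of invariant collective motion}, Invent. Math. \textbf{116} (1994), 309--328.

\bibitem{Kn2} F.~Knop, \emph{A Harish-Chandra homomorphism for reductive group actions}, Ann. of Math. \textbf{140} (1994), 253--288.

\bibitem{KK} F.~Knop and B.~Kr\"otz, \emph{Reductive group actions}, arXiv:1604.01005.

\bibitem{KKOS} B.~Kr\"otz, J.~J.~Kuit, E.~M.~Opdam and H.~Schlichtkrull, \emph{The infinitesimal characters of discrete series for real spherical spaces}, Geom. Funct. Anal. \textbf{30} (2020), 804--857.

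\bibitem{KS} B.~Kr\"otz and H.~Schlichtkrull, \emph{Finite orbit decomposition of real flag manifolds}, J. Eur. Math. Soc. \textbf{18} (2016), 1391--1403.

\bibitem{KuS} J.~J.~Kuit and E.~Sayag, \emph{The most continuous part of the Plancherel decomposition for a real spherical space}, arXiv:2202.02119.

\bibitem{SV} Y.~Sakellaridis and A.~Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

\end{thebibliography}

\end{document}
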